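# Conforming finite element BGG complexes on simplicial meshes in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct conforming finite element subcomplexes, on arbitrary triangulations in $\mathbb R^n$, of every weighted-homogeneous constant-coefficient complex with finite-dimensional polynomial cohomology. This class contains the smooth de Rham (Stokes), Hessian, elasticity, divdiv and conformal complexes. The discrete complexes have the correct cohomology on domains of any topology, and they admit local $L^2$-bounded commuting projections.

## 1. The problem and previous results

Finite element exterior calculus discretizes a complex by a subcomplex with a bounded commuting projection. For the $L^2$ de Rham complex this is known in every dimension [1]. For the Bernstein–Gelfand–Gelfand (BGG) complexes [3, 6] and for smoother de Rham complexes, the best results I know are the following.

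- **Dimensions two and three.** Smooth de Rham complexes were constructed by Neilan [22] and Chen–Huang [7, 8]. Chen–Huang [9] give general families of Hessian, elasticity and divdiv complexes. Conformal complexes are due to Hu–Lin–Shi [19] and Huang [20]. See [14] for recent work on split meshes.
- **Any dimension, in special cases.** There are BGG complexes on tensor-product meshes [5] and local smooth de Rham sequences on Alfeld splits [13]. There are also elements for the last slots of some BGG complexes; see the survey in [18].
- **Any dimension, without conformity.** Hu–Lin [18] construct form-valued forms with relaxed continuity and leave their cohomology open. Of conforming elements they write: "No systematic approach exists to cover all form indices in arbitrary dimensions."
- **Projections.** Hu–Liang–Lin [15] obtain the cohomology and local bounded projections, assuming exact bubble complexes and contractible extended patches. They verify exactness for two-dimensional examples and a three-dimensional Hessian complex.

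We solve the conforming problem for all slots, all dimensions and all triangulations.

The starting point is an idea of Li and Wu [21], who built nonconforming elements for scalar equations by treating all Sobolev orders together. If their degrees of freedom of order $m$ vanish on $u$, then those of order $m-1$ vanish on each $\partial_\ell u$. Integration in one barycentric coordinate leads back up. We apply both steps to the jet conditions that define conforming elements. A transfer lemma then carries the result from de Rham complexes to all the other complexes.

## 2. Results

Let $\mathbb P_d$ be the polynomials of degree at most $d$ and $\mathbb H_d$ the homogeneous ones of degree $d$. Both are zero for $d<0$. Let $\Lambda^p$ be the constant $p$-forms on $\mathbb R^n$. Fix an integer $m\ge1$.

### Complexes

A *weighted complex* $\mathcal E$ consists of finitely many Euclidean spaces $E^i=\bigoplus_{w=0}^mE^i_w$, $i\ge0$, and constant-coefficient operators $D$ from $E^i$-valued to $E^{i+1}$-valued functions, with $D^2=0$. The block of $D$ from $E^i_w$ to $E^{i+1}_{w'}$ must be homogeneous of order $w'-w$, and zero if $w'<w$.

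The complex of polynomial fields is the direct sum of the finite-dimensional complexes
$$P_a^i=\bigoplus_w\mathbb H_{a-w}\otimes E^i_w,\qquad a\ge0 .$$
Let $\mathcal H^\bullet$ be its cohomology. We say that $\mathcal E$ has *finite type* if $\mathcal H^\bullet$ is finite-dimensional. The following complexes have finite type.

1. The de Rham complex, with $\Lambda^i$ in weight $i$ and $m=n$.
2. The twisted complexes of [3, 6]. Here $E^i=\bigoplus_{j=0}^s\Lambda^i\otimes\mathbb V_j$ with weights $i+j$, and $D$ is $d$ plus an algebraic map lowering $j$ by one. Filtering by $j$ shows finite type.
3. The BGG complexes derived from these, which have the same polynomial cohomology. The Hessian, elasticity and divdiv complexes have $m=n+1$. The conformal Hessian and conformal deformation complexes have $m=n+2$.
4. The compatibility complex, given by a graded free resolution, of any homogeneous operator with finite-dimensional polynomial kernel. Its polynomial complex is the graded dual of the resolution.

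### Spaces

Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz polyhedral domain with a conforming triangulation $\mathcal T$. Call integers $\mathbf r=(r_0,\dots,r_{n-1})$ and $k$ *admissible* if
$$r_{n-1}\ge0,\qquad r_f\ge2r_{f+1}\quad(0\le f\le n-2),\qquad k\ge2r_0+1 .$$
Let $S_j$ be the space of piecewise $\mathbb P_{k-j}$ functions whose derivatives of order at most $r_f-j$ are single-valued on every $f$-dimensional face, $f<n$. A negative order imposes no condition. The space $S_0$ is the Hu–Lin–Wu element [16]. Put
$$V^i=\bigoplus_wS_w\otimes E^i_w,\qquad W^i=\bigoplus_wH^{m-w}(\Omega)\otimes E^i_w .$$
For an $n$-simplex $T$, let $h_T$ be its diameter and $\Omega_T$ the union of the simplices that meet it.

**Theorem 1.** Let $\mathcal E$ have finite type, and let $(\mathbf r,k)$ be admissible with $r_{n-1}\ge m-1$.

**(a)** Each $S_w$ is a finite element space with shape functions $\mathbb P_{k-w}$, and $V^\bullet$ is a subcomplex of $W^\bullet$. The inclusion induces isomorphisms on cohomology, and
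$$H^i(V)\cong\bigoplus_qH^q(\Omega;\mathbb R)\otimes\mathcal H^{i-q}.$$

**(b)** There are projections $\Pi:L^2(\Omega)\otimes E^i\to V^i$ such that $\Pi Du=D\Pi u$ whenever $u,Du\in L^2$, and
$$\sum_wh_T^w\|(\Pi u)_w\|_{L^2(T)}\le C\sum_wh_T^w\|u_w\|_{L^2(\Omega_T)}. \tag{1}$$
The constant depends only on $\mathcal E,\mathbf r,k$ and shape regularity.

**(c)** For integers $m\le t\le k+1$ and $0\le l\le t-w$,
$$|(u-\Pi u)_w|_{H^l(T)}\le Ch_T^{t-w-l}\sum_{w'}|u_{w'}|_{H^{t-w'}(\Omega_T)}. \tag{2}$$
Every $g\in DV^i$ equals $Dv$ for some $v\in V^i$ with $\|v\|_{W^i}\le C\|g\|_{W^{i+1}}$. This last constant also depends on $\Omega$.

When $E^i$ has a single weight, (1) is the ordinary local $L^2$ bound.

For the de Rham complex we can also drop the condition on $r_{n-1}$. Let $U^p$ consist of the forms in $S_p\otimes\Lambda^p$ whose pullback to every face is single-valued.

**Theorem 2.** For every admissible $(\mathbf r,k)$ with $k>n$, the spaces $U^p$ form a finite element subcomplex of the $L^2$ de Rham complex. The inclusion induces isomorphisms on cohomology, and there are commuting projections satisfying (1).

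For $\mathbf r=0$ this is a classical complex of [1]. For $r_{n-1}=1$ it starts with a $C^1$ element, of degree as low as $2^n+1$.

**Scope.** Finite type is necessary. Averaged Taylor polynomials [11] give a cochain retraction of $W^\bullet$ onto $\bigoplus_{a\le L}P_a$ for every $L$. So without finite type, $H^\bullet(W)$ is infinite-dimensional. Admissibility is necessary for $S_0$ to be a finite element space on all triangulations [17].

The least degree in Theorem 1 is $2^n(m-1)+1$, which is large. In dimensions two and three, lower degrees are known for particular complexes with weaker conformity. We compute cohomology relative to any subcomplex (Proposition 7), but we do not construct projections that preserve boundary conditions.

## 3. Towers and a transfer lemma

A *tower* $M$ is a sequence of vector spaces $M_j$, $j\ge0$, with commuting linear maps $\partial_1,\dots,\partial_n:M_j\to M_{j+1}$. A tower given only for $j\le m$ is extended by zero. Examples are $(S_j)$, $(\mathbb P_{k-j})$ and $(H^{m-j}(\Omega))$.

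Every tower yields complexes
$$(\mathcal EM)^i=\bigoplus_wM_w\otimes E^i_w,\qquad(\mathcal R_aM)^p=M_{a+p}\otimes\Lambda^p,$$
with differentials $D$ and $d$. Both constructions preserve short exact sequences. Call $M$ *acyclic* if $\mathcal R_aM$ is exact for $0\le a\le m-n$. Throughout, "exact" includes degree zero.

**Lemma 3.** Let $\mathcal E$ have finite type. Then $P_a$ is exact for $a>m-n$, and $\mathcal EM$ is exact for every acyclic tower $M$.

*Proof.* We use a Spencer-type double complex. Let $s$ be the largest $a$ for which $P_a$ is not exact, with $s=-1$ if there is none. Fix $L\ge\max(m,s+n)$, and write the polynomials in $P_a$ in an auxiliary variable $y$. For any tower $M$, set
$$A^{p,i}=\bigoplus_{a\ge0,\ a+p\le L}M_{a+p}\otimes\Lambda^p\otimes P_a^i .$$
Let $d=\sum_\ell dx_\ell\wedge\partial_\ell$ act through $M$, with $d=0$ where $a+p=L$. Let $d_y=\sum_\ell dx_\ell\wedge\partial/\partial y_\ell$, which lowers $a$ by one. These operators square to zero and anticommute. Both commute with the operator $D_y$ on $P_a$. Thus $d-d_y$ and $D_y$ make $A$ a double complex.

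Fix $i$ and a weight $w$, and filter the corresponding row by $t=a+p$. The map $d$ raises $t$, while $d_y$ preserves it. The piece with index $t$ is $M_t\otimes E^i_w$ tensored with
$$\mathbb H_{t-w}\otimes\Lambda^0\to\mathbb H_{t-w-1}\otimes\Lambda^1\to\cdots .$$
This complex is exact unless $t=w$. So the row has cohomology only at $p=0$, and evaluation at $y=0$ identifies that cohomology with $M_w\otimes E^i_w$. The inverse is the Taylor map
$$u\mapsto\sum_{|\gamma|\le L-w}\partial^\gamma u\;y^\gamma/\gamma!\,.$$
This map intertwines $D$ and $D_y$. Hence $H(\mathcal EM)\cong H(\operatorname{Tot}A)$.

Now filter $\operatorname{Tot}A$ by the subcomplexes $a\le a_0$. The piece with index $a$ is the tensor product of $P_a$ with $\mathcal R_aM$, the latter truncated to $p\le L-a$. By the Künneth formula this piece is exact for $a>s$. For $a\le s$ there is no truncation.

Suppose $s\ge0$, and take the tower with $M_{s+n}=\mathbb R$ and all other spaces zero. The pieces with $a<s$ vanish. The piece with $a=s$ is a shift of $P_s$, so it is not exact. Thus $\mathcal EM\neq0$, which forces $s+n\le m$. This proves the first claim.

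If $M$ is acyclic, every piece is now exact. This proves the second claim. ∎

## 4. A resolution by flags

A *mesh* will mean a finite abstract simplicial complex, pure of dimension $n$, whose vertices are placed in $\mathbb R^n$ so that each simplex is nondegenerate. It need not be embedded. This generality is used in a compactness argument in Section 6. Faces are nonempty and include the $n$-simplices, which are denoted by $T$.

Let $Q$ be a finite-dimensional space with a subspace $N(F)$ for each face $F$, where $N(T)=0$. Call this system *split* if for each $T$ there is a basis $\mathcal B_T$ of $Q$ such that:

1. each $N(F)$ with $F\subseteq T$ is spanned by part of $\mathcal B_T$;
2. for each $\beta\in\mathcal B_T$, the faces $F\subseteq T$ with $\beta\notin N(F)$ have a least element $F(\beta)$ under inclusion.

We say that $F$ *sees* $\beta$ if $\beta\notin N(F)$.

For a subcomplex $\Gamma$, possibly empty, let $S(\mathcal T,\Gamma)$ be the space of families $(u_T)$ in $Q$ with the following property. For each face $F$, the class $u_F\in Q/N(F)$ of $u_T$ is independent of $T\supseteq F$, and it is zero if $F\in\Gamma$.

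For each $F$ fix a simplex $T_F\supseteq F$. The *degrees of freedom at $F$* are the coefficients in $u_F$ of those $\beta\in\mathcal B_{T_F}$ with $F(\beta)=F$.

A *$q$-flag* is a chain $\sigma=(F_0\subsetneq\dots\subsetneq F_q)$, that is, a simplex of the barycentric subdivision. Put
$$N(\sigma)=\sum_tN(F_t),\qquad C^q(\mathcal T,\Gamma)=\bigoplus_{\sigma:\ F_q\notin\Gamma}Q/N(\sigma).$$
The simplicial coboundary, combined with the natural quotient maps, makes $C^\bullet$ a complex. This is in the spirit of Billera's homological approach to splines [4], with flags in place of faces.

**Proposition 4.** For a split system the following hold.

**(a)** The sequence $0\to S(\mathcal T,\Gamma)\to C^0\to C^1\to\cdots$ is exact.

**(b)** The degrees of freedom at the faces outside $\Gamma$ form a basis of $S(\mathcal T,\Gamma)^*$. Those at all faces $G\subseteq F$ vanish on $u$ if and only if $u_G=0$ for all $G\subseteq F$. Those at the faces of $T$ are unisolvent for $Q$.

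**(c)** For every submesh $\mathcal T'$, the restriction $S(\mathcal T)\to S(\mathcal T')$ is onto.

*Proof.* A $0$-cocycle is a family $(u_F)$ with $u_G\equiv u_F$ modulo $N(G)+N(F)$ whenever $G\subset F$. Taking $F=T$ shows that the $0$-cocycles are exactly $S(\mathcal T,\Gamma)$.

Filter $C^\bullet$ by the subcomplexes of cochains supported on flags whose largest face has dimension at least $f$. The successive quotients are direct sums of complexes $C_F$, $F\notin\Gamma$, where $C_F$ consists of the cochains on flags with largest face $F$.

Choose any $T\supseteq F$. For such a flag $\sigma$, the space $Q/N(\sigma)$ has as a basis the $\beta\in\mathcal B_T$ seen by every member of $\sigma$. So $C_F$ is a direct sum over the $\beta$ seen by $F$. The summand for $\beta$ is the augmented cochain complex, shifted by one, of the order complex of
$$\{G\subsetneq F:\ G\text{ sees }\beta\}.$$
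If $F(\beta)=F$, this poset is empty, and the summand is $\mathbb R$ in degree zero. Otherwise the poset has the least element $F(\beta)$. Its order complex is then a cone, so the summand is exact.

Thus $C_F$ has cohomology only in degree zero, where it equals
$$B(F)=\operatorname{span}\{\beta:F(\beta)=F\}\subseteq Q/N(F).$$
This proves (a). It also shows that $S(\mathcal T,\Gamma)$ is filtered with quotients $\bigoplus_FB(F)$, through the maps $u\mapsto u_F$. The degrees of freedom at $F$ are coordinates on $B(F)$, which gives the first claim of (b).

If $u_G=0$ for all $G\subsetneq F$, then $u_F\in B(F)$. The second claim of (b) follows by induction on dimension. Since $B(F)=H^0(C_F)$ does not depend on the choice of $T$, we have $\sum_{F\subseteq T}\dim B(F)=\dim Q$. The same induction, applied to a single element of $Q$, then gives unisolvence.

Finally, (c) follows from the exact sequence $0\to C(\mathcal T,\mathcal T')\to C(\mathcal T)\to C(\mathcal T')\to0$, because $H^1(C(\mathcal T,\mathcal T'))=0$. ∎

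Now let $(\mathbf r,k)$ be admissible and $0\le j\le k$. Write $r_F=r_{\dim F}$. Set $N_j(T)=0$ and, for $\dim F<n$,
$$N_j(F)=\{u\in\mathbb P_{k-j}:\ \partial^\gamma u|_F=0\text{ for }|\gamma|\le r_F-j\}.$$
The associated global space is $S_j(\mathcal T,\Gamma)$, which is $S_j$ when $\Gamma$ is empty. These conditions have the Li–Wu property
$$\partial_\ell N_j(F)\subseteq N_{j+1}(F). \tag{3}$$

The next lemma is essentially the lattice decomposition of [16, 8].

**Lemma 5.** The system $N_j$ is split by the barycentric monomials $\lambda^\alpha$, $|\alpha|=k-j$.

*Proof.* Let $\alpha(F^c)$ be the sum of the $\alpha_v$ over the vertices of $T$ outside $F$. For a proper face $F$, it is standard that $N_j(F)$ is spanned by the $\lambda^\alpha$ with $\alpha(F^c)>r_F-j$. Indeed, the $\lambda_v$ with $v\notin F$ are coordinates transverse to $F$, and the barycentric monomials of a fixed degree on $F$ are independent.

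The simplex $T$ sees every monomial. So it suffices to show that the faces seeing $\lambda^\alpha$ are closed under intersection. Let $F$ and $G$ be two such faces, neither containing the other. Then
$$\alpha((F\cap G)^c)\le r_F+r_G-2j .$$
If $F\cap G$ were empty, this would give $k-j\le2r_0-2j$, contradicting admissibility. So $F\cap G$ is a face of smaller dimension than both $F$ and $G$. Hence $r_{F\cap G}\ge r_F+r_G$, and $F\cap G$ sees $\lambda^\alpha$. ∎

## 5. Integration along a flag

In Sections 5–7 we assume the hypotheses of Theorem 1. By (3), each flag $\sigma$ defines a tower $N(\sigma)=(N_j(\sigma))_{j\le m}$.

**Lemma 6.** The tower $N(\sigma)$ is acyclic.

*Proof.* Choose a simplex $T$ containing the flag. Number its vertices so that each member of the flag has the form $[v_0,\dots,v_f]$. Use the affine coordinates $x_\ell=\lambda_\ell$, $1\le\ell\le n$. A member $F$ of dimension $f<n$ then spans the plane $x_{f+1}=\dots=x_n=0$. Therefore $(\mathcal R_aN(F))^p$ is spanned by the forms $x^\gamma dx_I$ with
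$$|I|=p,\qquad|\gamma|\le k-a-p,\qquad\gamma_{f+1}+\dots+\gamma_n>r_f-a-p. \tag{4}$$

The multidegree of $\omega=x^\gamma dx_I$ is $\mu=\gamma+\sum_{i\in I}e_i$. For $\mu\ne0$, let $\ell$ be the largest index with $\mu_\ell>0$, and put
$$\mathcal I\omega=\mu_\ell^{-1}\,x_\ell\,\iota_{\partial_\ell}\omega .$$
Up to sign, this integrates from $0$ to $x_\ell$ and removes $dx_\ell$ if $\ell\in I$. It is zero if $\ell\notin I$. Both $d$ and $\mathcal I$ preserve multidegree. Cartan's formula for the field $x_\ell\partial_\ell$ therefore gives $d\mathcal I\omega+\mathcal Id\omega=\omega$.

Let $\omega$ satisfy (4), with $0\le a\le m-n$. We claim that $\mu\ne0$ and $\ell>f$.

- If $p>f$, then $I$ contains an index greater than $f$.
- If $p\le f$, then $r_f-a-p\ge(m-1)-(m-n)-(n-1)=0$. So $\gamma_i>0$ for some $i>f$.

Hence $\mathcal I\omega$ is either zero or a multiple of a monomial form satisfying (4) with $p-1$ in place of $p$. The same operator $\mathcal I$ thus preserves $\mathcal R_aN(F)$ for every $F$ in the flag, and it contracts their sum. ∎

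**Proposition 7.** For every mesh $\mathcal T$ and every subcomplex $\Gamma$,
$$H^i(\mathcal ES(\mathcal T,\Gamma))\cong\bigoplus_qH^q(\mathcal T,\Gamma;\mathbb R)\otimes\mathcal H^{i-q}.$$

*Proof.* By (3), the resolutions of Proposition 4 for $0\le j\le m$ form an exact sequence of towers. So $\mathcal ES(\mathcal T,\Gamma)$ has the cohomology of $\operatorname{Tot}(\mathcal EC^\bullet)$.

Let $\mathbb P$ be the tower $(\mathbb P_{k-j})$. Let $c^\bullet$ be the real cochain complex of the barycentric subdivision of $(\mathcal T,\Gamma)$. The quotient maps give a surjection of double complexes $c^q\otimes\mathcal E\mathbb P\to\mathcal EC^q$. For each $q$ its kernel is $\bigoplus_\sigma\mathcal EN(\sigma)$, which is exact by Lemmas 6 and 3. So the two total complexes have the same cohomology.

Finally, $\mathcal E\mathbb P=\bigoplus_{a\le k}P_a$ has cohomology $\mathcal H^\bullet$ by Lemma 3, since $k\ge m$. The Künneth formula finishes the proof. ∎

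For $0\le a\le m-n$, the complex $\mathcal R_a$ is itself a weighted complex of finite type, with $\mathcal H^\bullet=\mathbb R$ in degree zero. In particular,
$$H^p(\mathcal R_aS(\mathcal T,\Gamma))\cong H^p(\mathcal T,\Gamma;\mathbb R). \tag{5}$$

## 6. Commuting projections

We represent each degree of freedom by a weight function, as in Arnold–Guzmán [2], and use a Čech double complex, as in Falk–Winther [12]. Our weights are themselves splines. No assumption on extended patches is needed.

### Local weights

For a face $\tau$, let $\mathcal T_\tau$ be the mesh formed by the $n$-simplices containing $\tau$. Let $\Gamma_\tau$ consist of its faces that do not contain $\tau$ or that lie in $\partial\Omega$. Put $\omega_\tau=|\mathcal T_\tau|\setminus|\Gamma_\tau|$.

The open star of $\tau$ in $\overline\Omega$ is a contractible manifold with boundary, and $\omega_\tau$ is its interior. So $\omega_\tau$ is contractible. By Poincaré duality,
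$$H^q(\mathcal T_\tau,\Gamma_\tau)=H^q_c(\omega_\tau)=\begin{cases}\mathbb R,&q=n,\\0,&q\ne n.\end{cases} \tag{6}$$

Let $\tilde S$ be the spline tower with the admissible parameters
$$\tilde r_f=2^{n-1-f}m,\qquad\tilde k=k+m+(n+1)(\tilde r_0+1).$$
Define
$$Z_w(\tau)=\tilde S_{m-w}(\mathcal T_\tau,\Gamma_\tau),\qquad Z^i(\tau)=\bigoplus_wZ_w(\tau)\otimes E^i_w .$$
Extended by zero, the members of $Z_w(\tau)$ are $C^w$ functions vanishing outside $\omega_\tau$. Thus $Z_w(\tau)\subset H^w_0(\Omega)$. Also $Z_w(\tau)\subseteq Z_w(\tau')$ for $\tau'\subseteq\tau$. Derivatives map $Z_{w+1}(\tau)$ to $Z_w(\tau)$, so the formal adjoint $D^*$ maps $Z^{i+1}(\tau)$ to $Z^i(\tau)$.

Write $V(\mathcal T_\tau)=\mathcal ES(\mathcal T_\tau)$, and let $D'$ denote the transpose of $D$ on dual spaces. Define
$$\rho:Z^i(\tau)\to V^i(\mathcal T_\tau)^*,\qquad(\rho z)(v)=\sum_T\int_Tz\cdot v .$$

**Lemma 8.** The map $\rho$ is onto, it satisfies $\rho D^*=D'\rho$, and its kernel $K^\bullet(\tau)$ is exact under $D^*$.

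*Proof.* Make the dual spaces $Z_w(\tau)^*$ into a tower $Z^*$ by setting $(\partial_\ell\mu)(z)=-\mu(\partial_\ell z)$. Integration defines maps $S_w(\mathcal T_\tau)\to Z_w(\tau)^*$.

These maps commute with $\partial_\ell$, by integration by parts. Indeed, for $w<m$ the members of $S_w$ and of $Z_{w+1}(\tau)$ are continuous, and the latter vanish on $\Gamma_\tau$. This gives $\rho D^*=D'\rho$.

The maps are injective, because $Z_w(\tau)$ contains $(\lambda_0\cdots\lambda_n)^{\tilde r_0+1}\mathbb P_k$ on each simplex separately. So $\rho$ is onto.

Let $0\le a\le m-n$. The wedge pairing identifies $(\mathcal R_aZ^*)^p$ with the dual of $(\mathcal R_{m-n-a}\tilde S(\mathcal T_\tau,\Gamma_\tau))^{n-p}$, and the differentials correspond up to sign. By (5) and (6), the cohomology of $\mathcal R_aZ^*$ is $\mathbb R$ in degree zero and vanishes otherwise. The same holds for $\mathcal R_aS(\mathcal T_\tau)$, by (5), since $\mathcal T_\tau$ is a cone.

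An injective cochain map is injective on $H^0$. So our map is an isomorphism on cohomology, and the tower $Z^*/S(\mathcal T_\tau)$ is acyclic. By Lemma 3, $\mathcal E(Z^*/S(\mathcal T_\tau))$ is exact. Its dual is $K^\bullet(\tau)$. ∎

### Proof of Theorem 1(b)

**Step 1: a complex for each face.** Fix orthonormal bases of the $E^i_w$ and take the degrees of freedom of $V^i$ componentwise. Let $X^i(F)\subseteq(V^i)^*$ be the span of those at the faces $G\subseteq F$. By Proposition 4(b), this is the annihilator of $\{v:v_G=0\text{ for all }G\subseteq F\}$. So (3) gives
$$D'X^i(F)\subseteq X^{i-1}(F).$$
By Proposition 4(c), we may regard $V^i(\mathcal T_\tau)^*$ as a subspace of $(V^i)^*$. It contains $X^i(F)$ whenever $\tau\subseteq F$.

Orient all faces. Let $Y_i(F)$ be the space of formal sums
$$\sum_{\tau\subseteq F}\tau\otimes z_\tau,\qquad z_\tau\in Z^{i-\dim\tau}(\tau),\quad\rho z_\tau\in X^{i-\dim\tau}(F).$$
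With $\partial\tau$ the simplicial boundary, define
$$b(\tau\otimes z)=\partial\tau\otimes z+(-1)^{\dim\tau}\tau\otimes D^*z,\qquad\epsilon\Big(\sum\tau\otimes z_\tau\Big)=\sum_{\dim\tau=0}\rho z_\tau .$$
Then $(Y(F),b)$ is a chain complex, and $Y(G)\subseteq Y(F)$ for $G\subseteq F$. The map $\epsilon$ factors as
$$Y(F)\xrightarrow{1\otimes\rho}c_\bullet(F)\otimes X(F)\longrightarrow X(F),$$
where $c_\bullet(F)$ is the simplicial chain complex of $F$ and the second map is the augmentation.

The first map is onto by Lemma 8. Its kernel $\bigoplus_\tau\tau\otimes K(\tau)$ is exact, as one sees by filtering by $\dim\tau$. The second map is onto with exact kernel, because $F$ is a simplex. Hence $\epsilon:Y(F)\to X(F)$ is a surjective chain map with exact kernel.

**Step 2: lifting the degrees of freedom.** We construct linear maps $\phi$ on the spaces $(V^i)^*$ with
$$\phi X^i(F)\subseteq Y_i(F),\qquad\epsilon\phi=\mathrm{id},\qquad b\phi=\phi D'.$$
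We use induction on $i$, all spaces being zero for $i<0$. For a degree of freedom $\xi$ at $F$ we must solve
$$\epsilon y=\xi,\qquad by=\phi D'\xi,\qquad y\in Y_i(F). \tag{7}$$
Choose $y_0\in Y_i(F)$ with $\epsilon y_0=\xi$. By the induction hypothesis, $\phi D'\xi-by_0$ is a cycle in $Y_{i-1}(F)\cap\ker\epsilon$. So it equals $by_1$ for some $y_1\in Y_i(F)\cap\ker\epsilon$. Then $y_0+y_1$ solves (7). Let $\phi\xi$ be the solution of least norm, for the norm specified in Step 3.

Let $\Phi\xi$ be the sum of the vertex components of $\phi\xi$, viewed as a function on $\Omega$. Then $\int v\cdot\Phi\xi=\xi(v)$ for $v\in V^i$. Moreover $\Phi D'=D^*\Phi$, because the two vertex contributions of each edge cancel.

Define $\Pi u\in V^i$ by
$$\xi(\Pi u)=\int_\Omega u\cdot\Phi\xi\qquad\text{for all }\xi\in(V^i)^*.$$
This is a projection, and $\Pi u|_T$ depends only on $u|_{\Omega_T}$. The operator $D^*$ differentiates a component of weight $w$ at most $w$ times, and $(\Phi\xi)_w\in H^w_0(\Omega)$. So for $u,Du\in L^2$,
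$$\xi(\Pi Du)=\int u\cdot D^*\Phi\xi=\int u\cdot\Phi D'\xi=\xi(D\Pi u).$$

**Step 3: the uniform bound.** Let $\mathcal P_F$ be the mesh of the $n$-simplices that meet $F$. The simplices around a vertex $v$ are connected through facets, because $\omega_v$ is connected. Shape regularity therefore bounds the number of simplices in $\mathcal P_F$ and the ratios of their diameters.

Move a vertex of $F$ to the origin, let $h=\operatorname{diam}\mathcal P_F$, and rescale:
$$\hat u_w(x)=h^wu_w(hx),\qquad\hat z_w(x)=h^{n-w}z_w(hx).$$
This commutes with $D$ and $D^*$ and preserves the pairing. On the rescaled patch, give $X(F)$ the norm in which the degrees of freedom are orthonormal. Give $Y(F)$ the Euclidean norm of the coefficients in the barycentric monomials. For $G\subseteq F$, the norms attached to $G$ and $F$ are uniformly equivalent on $X(G)$ and on $Y(G)$.

There are finitely many combinatorial types of patches, where the type records $F$, the faces on $\partial\Omega$ and the choices $T_G$ for $G\subseteq F$. For each type, the rescaled vertex positions lie in a compact set of configurations. In each of them, all simplices are nondegenerate and neighbours lie on opposite sides of their common facet.

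Each such configuration is a mesh in the sense of Section 4. Lemma 8 and Step 1 hold for it, with integrals taken simplex by simplex, because the groups $H^q(\mathcal T_\tau,\Gamma_\tau)$ depend only on the type.

By Proposition 4(b) and Lemma 8, the spaces $V^i(\mathcal T_\tau)$, $Z^i(\tau)$, $K^i(\tau)$, $Y_i(F)$ and $Y_i(F)\cap\ker\epsilon$ have dimensions that depend only on the type. Each is defined by linear conditions that depend continuously on the vertices, so each varies continuously.

The kernel of $(\epsilon,b)$ on $Y_i(F)$ is the space of $i$-cycles of the exact complex $\ker\epsilon$. Its dimension is therefore constant too. So the pseudoinverse of $(\epsilon,b)$ is continuous, and hence bounded on the compact set. The map $D'$ on $X(F)$ and the local nodal basis functions are bounded for the same reason.

Induction on $i$ in (7) now bounds $\phi:X^i(F)\to Y_i(F)$ uniformly. After rescaling, every degree of freedom of $\Pi u$ on $T$ is thus bounded by a constant times the $L^2$ norm of $\hat u$ on the patch. Scaling back gives (1). ∎

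## 7. Proof of Theorem 1(a) and (c)

Proposition 4 and Lemma 5 show that $S_w$ is a finite element space. Since $r_{n-1}\ge m-1$, the tower $(S_j)$ is a subtower of $M=(H^{m-j}(\Omega))$. So $V=\mathcal ES$ is a subcomplex of $W=\mathcal EM$. Proposition 7 computes $H^\bullet(V)$.

We use the following theorem of Costabel and McIntosh [10]. On a bounded Lipschitz domain, for every real $t$, the cohomology groups of
$$0\to H^t\otimes\Lambda^0\to H^{t-1}\otimes\Lambda^1\to\dots\to H^{t-n}\otimes\Lambda^n\to0$$
have dimensions equal to the Betti numbers of the domain.

Let $0\le a\le m-n$. Part (b), applied to $\mathcal R_a$, gives a cochain left inverse of the inclusion $\mathcal R_aS\to\mathcal R_aM$. So this inclusion is injective on cohomology. By (5) and the cited theorem the dimensions agree, so it is bijective on cohomology. Thus $M/S$ is acyclic. By Lemma 3, $W/V=\mathcal E(M/S)$ is exact. This proves (a).

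The projection $\Pi$ reproduces $\bigoplus_w\mathbb P_{k-w}\otimes E^i_w$. So (2) follows from (1), inverse estimates, and the Bramble–Hilbert lemma on the facet-connected patch $\Omega_T$ [11]. Taking $t=m$ shows that $\Pi$ is uniformly bounded on $W^i$.

The cohomology of $W$ is finite-dimensional, so $D:W^i\to W^{i+1}$ has closed range. Given $g\in DV^i$, choose $u\in W^i$ with $Du=g$ and $\|u\|_{W^i}\le C\|g\|_{W^{i+1}}$. Then $v=\Pi u$ satisfies $Dv=\Pi g=g$ and the required bound. ∎

## 8. Proof of Theorem 2

Let $\operatorname{tr}_F$ denote pullback to $F$. The space $U^p$ is the global space of the system
$$Q=\mathbb P_{k-p}\otimes\Lambda^p,\qquad N^p(F)=(N_p(F)\otimes\Lambda^p)\cap\ker\operatorname{tr}_F .$$
Clearly $dN^p(F)\subseteq N^{p+1}(F)$. Since pullbacks to facets are single-valued, $U^\bullet$ is a subcomplex of the $L^2$ de Rham complex.

**The system is split.** For each $\alpha$ with $|\alpha|=k-p>0$, choose a vertex $v(\alpha)$ in its support. The forms $\lambda^\alpha d\lambda_I$ with $|I|=p$ and $v(\alpha)\notin I$ are a basis of $Q$.

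Such a form has nonzero pullback to $F$ exactly when $F$ contains the face $F_1=\operatorname{supp}\alpha\cup I$. The nonzero pullbacks are independent. So $N^p(F)$ is spanned by basis elements. Moreover, $F$ sees $\lambda^\alpha d\lambda_I$ exactly when $F\supseteq F_1$ or $F$ sees the scalar $\lambda^\alpha$ in the system $N_p$.

Let $G$ be the least face that sees $\lambda^\alpha$. If $G=T$, the least face that sees the form is $F_1$. Otherwise $\alpha(G^c)\le r_G-p<|\alpha|$, so $G\cap\operatorname{supp}\alpha$ is nonempty and also sees $\lambda^\alpha$. Hence $G\subseteq\operatorname{supp}\alpha\subseteq F_1$, and $G$ is the least face that sees the form. Proposition 4 therefore applies.

**The complexes $N^\bullet(\sigma)$ are exact.** Use the coordinates of Lemma 6. The space $N^p(F)$ is spanned by the monomial forms that satisfy (4) with $a=0$ and involve some $x_i$ or $dx_i$ with $i>f$. The inequality $\ell>f$ now holds by definition, so $\mathcal I$ again contracts $N^\bullet(\sigma)$.

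The proof of Proposition 7, with this fact and the polynomial Poincaré lemma, gives $H^p(U(\mathcal T))\cong H^p(\mathcal T;\mathbb R)$ on every mesh.

**Projections.** Use Section 6 with $m=n$, $\mathcal E=\mathcal R_0$ and $U$ in place of $V$. Only the proof of Lemma 8 changes. Integration gives an injective map $U(\mathcal T_\tau)\to\mathcal R_0Z^*$. It is a cochain map by Stokes' theorem, since pullbacks to facets are single-valued. Both complexes have cohomology $\mathbb R$ in degree zero only. So the quotient is exact, and so is its dual $K(\tau)$. Steps 1–3 are unchanged.

The projections make the inclusion into the $L^2$ de Rham complex injective on cohomology. On both sides the dimensions are the Betti numbers [1], so the inclusion induces isomorphisms. ∎
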